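\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\title[Nodal sets for the fractional Laplace operator]{Nodal sets and unique continuation for eigenfunctions of the fractional Laplace operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
The upper bound in Yau's conjecture is proved for the operator $(-\Delta)^{\alpha/2}$ ($\alpha\in(0,2)$) with zero exterior condition: in a domain with connected real-analytic boundary, the nodal set of an eigenfunction with eigenvalue $\lambda$ has measure at most $C\lambda^{1/\alpha}$. In an arbitrary bounded open set we obtain a spectral inequality with constant $\exp(C\lambda^{1/\alpha})$, and the bound $C\lambda^{1/\alpha}$ for the order of vanishing. These orders are sharp. As an application, for $\alpha>1$ the fractional heat equation is shown to be null controllable in every dimension, in any time, from every set of positive measure.
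\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Let $D\sub\R^d$ be a bounded open set, $\alpha\in(0,2)$ and $\A=(-\Delta)^{\alpha/2}$. This article is concerned with the solutions of
\begin{equation}\label{eq:problem}
 \A\ph=\lambda\ph\quad\text{in } D,\qquad \ph=0\quad\text{in }\R^d\setminus D .
\end{equation}
Denote the eigenvalues by $\lambda_1\le\lambda_2\le\dots$, and let $\ph_n$ be any corresponding real orthonormal basis of $L^2(D)$. We call $\mu_n=\lambda_n^{1/\alpha}$ the frequency of $\ph_n$, and $Z_n=\{x\in D:\ph_n(x)=0\}$ its nodal set. When $D$ is an interval, Kwa\'snicki~\cite{K} found the asymptotics of $\lambda_n$ and showed that $\ph_n$ is close to a sine wave. No comparable description exists for $d\ge2$. Our results say that $\ph_n$ nevertheless cannot vanish more often, or more strongly, than a wave of frequency $\mu_n$.

\begin{theorem}\label{th:nodal}
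Suppose that $d\ge2$ and that $\partial D$ is a connected real-analytic hypersurface. There is a constant $C$ such that
\[
 \haus^{d-1}(Z_n)\le C\lambda_n^{1/\alpha},\qquad n\ge1 .
\]
\end{theorem}

Here $\haus^{d-1}$ is the Hausdorff measure. The next two theorems require no regularity and no connectedness.

\begin{theorem}\label{th:spec}
Let $D$ be any bounded open set, and let $\omega\sub\R^d\setminus\partial D$ have positive measure. There is a constant $C$ such that for all $\mu>0$ and all $u=\sum_{\mu_n\le\mu}c_n\ph_n$,
\begin{equation}\label{eq:spec}
 \|u\|_{L^2(D)}\le Ce^{C\mu}\bigl(\|u\|_{L^2(\omega)}+\|\A u\|_{L^2(\omega)}\bigr).
\end{equation}
Furthermore, if $K\sub D$ is compact, then $\haus^{d-1}(Z_n\cap K)\le C_K\mu_n$, and the order of vanishing of $\ph_n$ at any point of $K$ is at most $C_K\mu_n$.
\end{theorem}

Let $\A_D$ be the self-adjoint operator on $L^2(D)$ associated with~\eqref{eq:problem}. For a set $\omega$ of positive measure, put $\B u=u|_\omega$ if $\omega\sub D$, and $\B u=(\A u)|_\omega$ if $\dist(\omega,D)>0$. In both cases $\B:L^2(D)\to L^2(\omega)$ is bounded.

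\begin{theorem}\label{th:control}
Let $\alpha\in(1,2)$, let $D$ be any bounded open set, and let $\omega$ be of either kind. There is a constant $C$ such that for all $T>0$ and $u\in L^2(D)$,
\begin{equation}\label{eq:obs}
 \|e^{-T\A_D}u\|_2^2\le C\exp\bigl(CT^{-1/(\alpha-1)}\bigr)\int_0^T\|\B e^{-t\A_D}u\|_{L^2(\omega)}^2\,dt .
\end{equation}
\end{theorem}

By the usual duality, \eqref{eq:obs} means that every solution of the fractional heat equation in $D$ can be driven to zero at time $T$. The control is a source term supported in $\omega$ in the first case, and an exterior value supported in $\omega$ in the second.

The dependence on the frequency in Theorems~\ref{th:nodal} and~\ref{th:spec} is optimal for a ball (Proposition~\ref{prop:sharp}). The condition $\alpha>1$ cannot be relaxed: see Proposition~\ref{prop:fail} for $\alpha<1$, and~\cite{BH} for $\alpha=1$ in an interval. The generality of Theorems~\ref{th:spec} and~\ref{th:control} is a nonlocal effect, since for $\alpha=2$ both fail as soon as $\omega$ misses a component of $D$.

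\bigskip

Section~\ref{sec:aux} contains two estimates for holomorphic functions. In Section~\ref{sec:half} we study how smallness of an eigenfunction is transferred to its extension to the half-space $\R^d\times(0,\infty)$, and back. This gives Theorem~\ref{th:spec} in Section~\ref{sec:spec}. Theorem~\ref{th:nodal} depends on the boundary value $b_n$ of $\ph_n(x)/\dist(x,\partial D)^{\alpha/2}$. In Section~\ref{sec:bdry} we prove that $b_n^2$ is analytic, with a bound $e^{C\mu_n}$. In Section~\ref{sec:nodal} we show that in every $C^{1,1}$ domain the measure of $Z_n$ is controlled by $\mu_n$ and the integral of $\log(1/|b_n|)$, and Theorem~\ref{th:nodal} follows. Theorem~\ref{th:control} and the optimality statements are proved in Section~\ref{sec:further}.

\bigskip

For the Laplace operator, Yau conjectured that the nodal measure is comparable to the frequency. Donnelly and Fefferman proved this in the analytic category, together with the sharp bound for the order of vanishing~\cite{DF88,DF90}. The sharp upper bound for Euclidean domains with $C^1$ boundary is due to Logunov, Malinnikova, Nadirashvili and Nazarov~\cite{LMNN}, and the one for analytic Steklov problems to Zelditch~\cite{Ze}. For the problem~\eqref{eq:problem} in an interval, Ba\~nuelos and Kulczycki~\cite{BK} bounded the number of zeros by $2n-2$ when $\alpha=1$, and Zhang~\cite{Zh} recently proved that it equals $n-1$ for all $\alpha$. In higher dimensions there is no analogue of Courant's bound that is uniform in the domain~\cite{Abs}. Unique continuation for fractional equations was established in~\cite{FF,R15}, quantitative versions on compact manifolds in~\cite{R17}, and local estimates of nodal sets of $\alpha$-harmonic functions in~\cite{STT}. We know of no earlier bound for $\haus^{d-1}(Z_n)$ in terms of $\lambda_n$ when $d\ge2$.

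Inequality~\eqref{eq:spec} is a counterpart of the spectral inequality of Lebeau, Robbiano and Jerison~\cite{LR,JL}. For an interval, null controllability was deduced from the eigenvalue asymptotics of~\cite{K} by Biccari and Hern\'andez-Santamar\'ia~\cite{BH} (interior control), and by Warma and Zamorano~\cite{WZ} (exterior control). The multidimensional case is posed as an open problem in~\cite{BWZ}; observation from a part of the boundary given by the multiplier method is treated in~\cite{BWZ2}.

Several of our tools are borrowed. Nodal sets are estimated by complexification, as in~\cite{DF88}, on balls of Whitney type, as in~\cite{LMNN}. Propagation of smallness through the extension variable was used by R\"uland and Salo~\cite{RS}. The separate treatment of low and high frequencies in Lemma~\ref{lem:down} resembles Carleman estimates for the Zaremba problem~\cite{CR}. The passage from~\eqref{eq:spec} to~\eqref{eq:obs} follows Miller~\cite{M}. We do not prove the lower bound in Yau's conjecture; this and two other open questions are stated at the end.

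\bigskip

We now fix the definitions. Let $\F$ be the closure of $C_c^\infty(D)$ in $H^{\alpha/2}(\R^d)$, and
\[
 \E(f,g)=\frac{c_{d,\alpha}}2\iint\frac{(f(x)-f(x'))(g(x)-g(x'))}{|x-x'|^{d+\alpha}}\,dx\,dx' ,
\]
where $c_{d,\alpha}$ is such that $\E(f,f)=(2\pi)^{-d}\int|\xi|^\alpha|\hat f(\xi)|^2d\xi$ for real $f$. The operator $\A_D$ corresponds to the form $\E$ with domain $\F$, and we use the norm $\|f\|_\F=\E(f,f)^{1/2}$. The heat kernel of $\A_D$ is dominated by that of $\A$, which gives the standard bounds
\begin{equation}\label{eq:apriori}
 \|\ph_n\|_\infty\le C\mu_n^{d/2},\qquad \#\{n:\mu_n\le\mu\}\le C\mu^d .
\end{equation}

\begin{notation}
The letters $C,c>0$ and $\theta\in(0,1)$ stand for constants which may change from line to line, and which never depend on the eigenfunction or on its frequency. We write $\ph,\lambda,\mu$ when the index is irrelevant, and we set $a=1-\alpha\in(-1,1)$.
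\end{notation}

\section{Auxiliary estimates}
\label{sec:aux}

The first lemma is classical (cf.~\cite{DF88}); we include the short proof.

\begin{lemma}\label{lem:hol}
Let $K$ be a compact connected subset of a real-analytic $k$-dimensional manifold, $\Omega$ a complex neighborhood of $K$, and $\omega\sub K$ a set of positive measure. There are a complex neighborhood $\Omega'$ of $K$ and constants $C,\theta$ such that every nonzero holomorphic $f$ with $|f|\le S$ in $\Omega$ satisfies
\begin{gather}
 \sup_{\Omega'}|f|\le CS^{1-\theta}\|f\|_{L^2(\omega)}^\theta ,\label{eq:small}\\
 \int_K\log\frac S{|f|}+\haus^{k-1}(K\cap\{f=0\})\le C+C\log^+\frac S{\|f\|_{L^2(\omega)}} .\label{eq:zeros}
\end{gather}
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is connected and $S=1$. Put $g=-\log|f|\ge0$. Consider first the unit disc in one variable. By the Riesz representation of the superharmonic function $g$, both $\int_{-1/2}^{1/2}g$ and the number of zeros of $f$ in $[-\frac12,\frac12]$ are at most $Cg(w)$, for any $|w|\le\frac12$. Applying this in one variable after another, we see that in a polydisc the integral of $g$ over the real cube of half the size is at most $Cg(w)$, for any $w$ in the polydisc of half the size.

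Cover $K$ by finitely many such open cubes with connected union $K'$, and let $\Omega'$ be the union of the smaller polydiscs. Passing from a cube to an overlapping one, we obtain $\int_{K'}g\le C\inf_{\Omega'}g$. Jensen's inequality on $\omega$ now gives~\eqref{eq:small}. Since $\inf_{\Omega'}g\le C+\log^+(1/\|f\|_{L^2(\omega)})$, the integral in~\eqref{eq:zeros} is estimated as well. Finally, the measure of the zero set in a cube is bounded by the number of zeros on segments parallel to the axes, integrated over these segments, and hence by $C\int_{K'}g$.
\end{proof}

For $(x,y)\in\R^d\times(0,\infty)$, let $L=\Delta_x+y^{-a}\partial_y\,y^a\partial_y$.

\begin{lemma}\label{lem:cauchy}
There is $c_0=c_0(d,\alpha)>0$ with the following property. Let $\rho>0$ and $0\le y_0<c_0\rho$, and let $f,g$ be bounded and holomorphic in the complex $\rho$-neighborhood of an open set $V\sub\R^d$. Then the problem
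\[
 LW=0,\qquad W=f\ \text{ and }\ y^a\partial_yW=g\quad\text{at } y=y_0,
\]
has a solution in $V\times[y_0,c_0\rho]$ such that
\[
 \bigl(|W|+|\nabla_xW|+|y^a\partial_yW|\bigr)(x,y)\le C_\rho\sup_{|w-x|<\rho}\bigl(|f(w)|+|g(w)|\bigr).
\]
It is the only solution for which the functions $W(\cdot,y)$ are holomorphic and uniformly bounded in a complex $\rho$-neighborhood of $V$. For entire $f,g$ one can take $V=\R^d$ without assuming boundedness.
\end{lemma}

\begin{proof}
Let $e(y)=\int_{y_0}^yt^{-a}dt$ and $Jh(y)=\int_{y_0}^yt^{-a}\int_{y_0}^ts^ah(s)\,ds\,dt$. The problem is equivalent to $W=f+eg-J\Delta_xW$, and iteration leads to
\[
 W=\sum_{m=0}^\infty\bigl((J^m1)(-\Delta)^mf+(J^me)(-\Delta)^mg\bigr).
\]
Since $J(y^p)\le y^{p+2}/((p+2)(p+1+a))$, we have $0\le J^m1\le C^my^{2m}/(2m)!$ and $0\le J^me\le eJ^m1$. By Cauchy's inequalities, $|\Delta^mf(x)|\le(C/\rho)^{2m}(2m)!\sup_{|w-x|<\rho}|f|$, and similarly for $g$. Hence the series converges geometrically for $y\le c_0\rho$, also after applying $\nabla_x$ or $y^a\partial_y$. The same bounds show that the remainder $J^m(-\Delta_x)^mW$ tends to zero for any solution in the stated class.
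\end{proof}

\section{Estimates for half-space}
\label{sec:half}

We recall the extension of Caffarelli and Silvestre~\cite{CS}. For $u\in\F$, let
\begin{equation}\label{eq:poisson}
 U(x,y)=c\int_D\frac{y^\alpha u(x')}{(y^2+|x-x'|^2)^{(d+\alpha)/2}}\,dx' ,
\end{equation}
with $c$ such that $U(\cdot,0)=u$. Then $LU=0$ for $y>0$. The Fourier transform in $x$ is $\hat U(\xi,y)=\kappa(y|\xi|)\hat u(\xi)$, where $\kappa(t)$ is a multiple of $t^{\alpha/2}K_{\alpha/2}(t)$, so that $ce^{-2t}\le\kappa(t)\le1$. For compactly supported $V$ in the Sobolev space with weight $y^a$,
\begin{equation}\label{eq:weak}
 \iint\nabla U\cdot\nabla V\,y^a\,dx\,dy=k_\alpha\,\E(u,V(\cdot,0)),
\end{equation}
where $k_\alpha>0$. In particular, $y^a\partial_yU=-k_\alpha\A u$ at $y=0$.

Write $\|U\|_Q^2=\iint_QU^2y^adx\,dy$, omitting $Q$ if it is the whole half-space, and let $Q(x_0,r)=B(x_0,r)\times(0,r)$. The constants in this section do not depend on $D$. We may therefore state the results at scale $1$; at scale $r$ the frequency $\mu$ is replaced by $\mu r$.

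Let $U$ be the extension of an eigenfunction $\ph$, and let $\psi\in C_c^\infty(\R^d\times[0,\infty))$. The trace of $V=\psi^2U$ belongs to $\F$, so by~\eqref{eq:weak},
\[
 \|\nabla(\psi U)\|^2=k_\alpha\mu^\alpha\int\psi(x,0)^2\ph(x)^2dx+\|U\nabla\psi\|^2 .
\]
Rescaling the one-dimensional trace inequality gives $\mu^\alpha\int V(x,0)^2dx\le\eps\|\partial_yV\|^2+C_\eps\mu^2\|V\|^2$ for every $\eps>0$. Therefore
\begin{equation}\label{eq:cacc}
 \|\nabla(\psi U)\|\le C\bigl(\mu\|\psi U\|+\|U\nabla\psi\|\bigr).
\end{equation}
Note that the support of $\psi$ is allowed to cross $\partial D\times\{0\}$.

\begin{lemma}\label{lem:analytic}
Let $U$ be the extension of $\ph$, and $B(x_0,1)\sub D$. For $0\le y\le\frac34$, the function $U(\cdot,y)$ extends holomorphically to the complex $c$-neighborhood of $B(x_0,\frac34)$, and it is bounded there by $Ce^{\mu}\|U\|_{Q(x_0,1)}$.
\end{lemma}

\begin{proof}
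Over $B(x_0,1)$, difference quotients of $U$ in $x$ satisfy the same weak equation as $U$. Hence~\eqref{eq:cacc} holds for all derivatives $\partial_x^\beta U$, provided that $\psi$ is supported over this ball. Let $|\beta|=n$. Using $n+1$ nested cutoffs between $Q(x_0,\frac78)$ and $Q(x_0,1)$, we obtain
\[
 \|\partial_x^\beta U\|_{Q(x_0,7/8)}+\|\nabla\partial_x^\beta U\|_{Q(x_0,7/8)}\le C^{n+1}(n+1+\mu)^{n+1}\|U\|_{Q(x_0,1)} .
\]
Apply the Sobolev embedding in $x$, and the embedding of $H^1(y^ady)$ into $L^\infty$ in $y$, valid for $|a|<1$. Since $(k+\mu)^k\le k!\,e^{k+\mu}$, it follows that $|\partial_x^\beta U|\le C^{n+1}n!\,e^\mu\|U\|_{Q(x_0,1)}$ on $Q(x_0,\frac34)$.
\end{proof}

The next lemma carries smallness from $D$ into the half-space.

\begin{lemma}\label{lem:up}
Let $B(x_0,1)\sub D$ and $R\ge1$. Let $\omega\sub B(x_0,\frac12)$ have positive measure, and let $T\sub Q(x_0,R)$ be compact. Denote by $U$ the extension of $u=\sum_{\mu_n\le\mu}c_n\ph_n$, by $U_n$ that of $\ph_n$, and put $S=e^{2\mu}\sum|c_n|\,\|U_n\|_{Q(x_0,R)}$. Then
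\[
 \sup_T|U|\le CS^{1-\theta}\bigl(\|u\|_{L^2(\omega)}+\|\A u\|_{L^2(\omega)}\bigr)^\theta ,
\]
with $C,\theta$ depending only on $d$, $\alpha$, $R$ and the position of $\omega$ and $T$ relative to $x_0$.
\end{lemma}

\begin{proof}
Let $\eta$ denote the sum of the two norms. By Lemma~\ref{lem:analytic}, the functions $u$, $\A u=\sum c_n\lambda_n\ph_n$ and $U(\cdot,y)$, $y\le\frac34$, are holomorphic and bounded by $CS$ in a fixed complex neighborhood of $B(x_0,\frac34)$. By~\eqref{eq:small}, $u$ and $\A u$ are bounded by $CS^{1-\theta}\eta^\theta$ in a fixed complex neighborhood of $B(x_0,\frac12)$. By Lemma~\ref{lem:cauchy} with $y_0=0$, the same bound holds for $U$ in $B(x_0,\frac12)\times(0,c)$.

For $y>0$ the operator $L$ is elliptic with analytic coefficients. Thus $U$ is holomorphic, and bounded by $C\|U\|_{Q(x_0,R)}\le CS$, in a fixed complex neighborhood of any compact subset of $Q(x_0,R)$. It remains to use~\eqref{eq:small} in $d+1$ variables.
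\end{proof}

We now go in the opposite direction. The point of the following result is that $x_0$ may lie on or near $\partial D$, about which nothing is assumed.

\begin{lemma}\label{lem:down}
There are $R\ge8$, $C$ and $\theta$, depending only on $d$ and $\alpha$, such that the extension $U$ of any eigenfunction satisfies
\[
 \|U\|_{Q(x_0,1)}\le Ce^{C\mu}\,\|U\|_{Q(x_0,R)}^{1-\theta}\,\|U\|_T^\theta ,\qquad T=B(x_0,R-1)\times(1,3),
\]
for every $x_0\in\R^d$.
\end{lemma}

\begin{proof}
Assume that $x_0=0$ and $\|U\|_{Q(0,R)}=1$, and let $\eps=\|U\|_T\le1$. Choose a cutoff $\chi(x)$ equal to $1$ for $|x|\le R/2$ and supported in $|x|<R-1$, with derivatives bounded independently of $R$. Choose a cutoff $\eta(y)$ equal to $1$ for $y\le1$ and supported in $y<2$. For $\tau\ge1+\mu$, put
\[
 V(x,y)=\chi(x)\eta(y)e^{-\tau|x|^2/R}\,U(x,y).
\]
Until $R$ is fixed, only the constants denoted by $C_R$ depend on it.

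The logarithmic gradient of the Gaussian factor is at most $2\tau$ on the support of $\chi$. Hence, by~\eqref{eq:cacc},
\[
 \|\nabla V\|\le C\bigl(\tau\|V\|+\eps+e^{-\tau R/4}\bigr).
\]
It follows that for a suitable $M=M(d,\alpha)$, the part of $V$ with frequencies $|\xi|>M\tau$ in $x$ has norm at most $\frac12\|V\|+\eps+e^{-\tau R/4}$.

Let now $|\xi|\le M\tau$ and $0<y_0<2$. Put $g(x)=\exp(-\tau|x|^2/R-i\xi\cdot x)$, and let $W$ be the solution of $LW=0$ with $W=0$ and $y^a\partial_yW=g$ at $y=y_0$. By Lemma~\ref{lem:cauchy} with $\rho=3/c_0$, for $y_0\le y\le3$ we have
\[
 |W|+|\nabla_xW|+|y^a\partial_yW|\le C\sup_{|w-x|<\rho}|g(w)|\le C\exp\Bigl(C_1\tau-\frac{\tau|x|^2}{2R}\Bigr),
\]
where $C_1=\rho^2+M\rho$. Let $\zeta(x,y)=\chi(x)\eta_1(y)$, where $\eta_1=1$ for $y\le2$ and $\eta_1$ is supported in $y<3$. Since $W$ vanishes at $y=y_0$, Green's formula gives
\[
 \int\chi(x)U(x,y_0)g(x)\,dx=-\iint_{y>y_0}U\,L(\zeta W)\,y^a\,dx\,dy .
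\]
The function $L(\zeta W)=2\nabla\zeta\cdot\nabla W+WL\zeta$ is supported in the union of $T$ and the region $|x|\ge R/2$. Therefore $|\hat V(\xi,y_0)|\le C_Re^{C_1\tau}(\eps+e^{-\tau R/8})$.

Combining the two ranges of frequencies, we find that
\[
 \|U\|_{Q(0,1)}\le e^\tau\|V\|\le C_Re^{C_2\tau}\bigl(\eps+e^{-\tau R/8}\bigr),\qquad C_2=C_1+d+1 .
\]
Fix $R=8(C_2+1)$ and take $\tau=1+\mu+(C_2+1)^{-1}\log(1/\eps)$. The lemma follows with $\theta=1/(C_2+1)$.
\end{proof}

\section{Proof of Theorem~\ref{th:spec}}
\label{sec:spec}

After a dilation and a reduction of $\omega$, we may assume that $\omega\sub B(x_0,\frac12)$, where the closure of $B(x_0,1)$ is contained in $D$ or is disjoint from $\overline D$. Let $\|u\|_2=1$, and let $U$ be the extension of $u$.

Since $\E(u,u)\le\mu^\alpha$, at least half of $\|\hat u\|_2^2$ comes from the ball $|\xi|\le2^{1/\alpha}\mu$. The lower bound for $\kappa$ gives
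\[
 \|U(\cdot,1)\|_{L^2(\R^d)}\ge ce^{-C\mu}.
\]
To localize this estimate, identify $\R^d\cup\{\infty\}$ with the unit sphere of $\R^{d+1}$ by stereographic projection. For $x'\in D$, the function $(1+|x-x'|^2)/(1+|x|^2)$ of $x$ becomes the restriction to the sphere of an affine function, and it is bounded above and below uniformly in $x'$. Hence, by~\eqref{eq:poisson}, $F(x)=(1+|x|^2)^{(d+\alpha)/2}U(x,1)$ is holomorphic and bounded by $C$ in a fixed complex neighborhood of the sphere. As $\|U(\cdot,1)\|_2\le C\sup|F|$, inequality~\eqref{eq:small} on the sphere yields
\begin{equation}\label{eq:top}
 \sup_{x\in B(x_0,1)}|U(x,1)|\ge ce^{-C\mu}.
\end{equation}

Suppose that $B(x_0,1)\sub D$. Apply Lemma~\ref{lem:up} with $R=2$ and $T=\overline{B(x_0,1)}\times\{1\}$. We have $\|U_n\|_{Q(x_0,2)}\le C$ because $\kappa\le1$, so $S\le Ce^{C\mu}$ by~\eqref{eq:apriori}. Comparison with~\eqref{eq:top} proves~\eqref{eq:spec}. If the ball lies outside $\overline D$, then~\eqref{eq:poisson} and the integral formula for $\A u$ show directly that $U(\cdot,y)$ and $\A u$ are holomorphic and bounded by $C$ near it. The proof of Lemma~\ref{lem:up} then applies with $S=C$, and~\eqref{eq:spec} follows again.

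Let $K\sub D$ be compact. By Lemma~\ref{lem:analytic}, there is $r>0$ such that $\ph_n$ is holomorphic and bounded by $e^{C\mu_n}$ in the complex ball of radius $4r$ about each $x\in K$. (Constant factors are absorbed, since $\mu_n\ge\mu_1>0$.) Each ball $B(x,r)$, $x\in K$, contains one of finitely many fixed balls, so~\eqref{eq:spec} gives $\|\ph_n\|_{L^2(B(x,r))}\ge e^{-C\mu_n}$. The bound for $\haus^{d-1}(Z_n\cap K)$ is now a consequence of~\eqref{eq:zeros}. If $\ph_n$ vanishes to order $N$ at $x$, then by the Schwarz lemma $|\ph_n|\le4^{-N}e^{C\mu_n}$ in $B(x,r)$, and thus $N\le C\mu_n$. \qed

\section{Boundary values of eigenfunctions}
\label{sec:bdry}

Suppose that $D$ is of class $C^{1,1}$. Let $\delta(x)=\dist(x,\partial D)$, and let $\nu$ and $\sigma$ be the outer normal and the surface measure. Ros-Oton and Serra~\cite{ROS} proved that the norm of $\ph/\delta^{\alpha/2}$ in $C^\gamma(\overline D)$ is at most $C\|\lambda\ph\|_\infty$, for some $\gamma>0$. By~\eqref{eq:apriori},
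\begin{equation}\label{eq:holder}
 \|\ph/\delta^{\alpha/2}\|_{C^\gamma(\overline D)}\le C\mu^{\alpha+d/2}.
\end{equation}
We denote the restriction of $\ph/\delta^{\alpha/2}$ to $\partial D$ by $b$ (or $b_n$).

We also need the Pohozaev identity of~\cite{ROS2}, in the form given by Djitte, Fall and Weth~\cite{DFW}. For every Lipschitz vector field $Y$ on $\R^d$,
\begin{equation}\label{eq:poh}
 \Gamma(1+\tfrac\alpha2)^2\int_{\partial D}b^2\,Y\cdot\nu\,d\sigma=\lambda\int_D\ph^2\dv Y\,dx-\E_Y(\ph,\ph),
\end{equation}
where $\E_Y$ is obtained from $\E$ by multiplying the kernel by
\[
 \dv Y(x)+\dv Y(x')-(d+\alpha)\frac{(Y(x)-Y(x'))\cdot(x-x')}{|x-x'|^2}\,.
\]
For $Y(x)=x$ the right-hand side of~\eqref{eq:poh} equals $\alpha\lambda$, and so
\begin{equation}\label{eq:blow}
 \int_{\partial D}b^2\,d\sigma\ge c\lambda_1>0 .
\end{equation}

\begin{lemma}\label{lem:b}
If $\partial D$ is real-analytic, then $b^2$ extends holomorphically to a complex neighborhood of $\partial D$ independent of the eigenfunction, and it is bounded there by $Ce^{C\mu}$.
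\end{lemma}

\begin{proof}
\emph{Step 1: tangential flows.} Let $-\Delta p=1$ in $D$ and $p=0$ on $\partial D$. Then $p$ is analytic in a neighborhood of $\overline D$ (see~\cite{MN}), and $\nabla p\ne0$ on $\partial D$ by Hopf's lemma. Let $G$ be the union of $\overline D$ and a thin outer collar $\{-\eps<p<0\}$. The vector fields $(\partial_ip)\partial_j-(\partial_jp)\partial_i$, which we call $X_1,\dots,X_m$, are analytic and divergence-free, they annihilate $p$, and they span every tangent space of $\partial D$. Their flows $\Phi^i_t$ preserve $D$, $G$, the Lebesgue measure, and the measure $d\sigma/|\nabla p|$ on $\partial D$.

For a word $I=(i_1,\dots,i_n)$ and $t=(t_1,\dots,t_n)$, put $\Phi_t=\Phi^{i_1}_{t_1}\circ\dots\circ\Phi^{i_n}_{t_n}$, and
\[
 X_If=\partial_{t_1}\cdots\partial_{t_n}(f\circ\Phi_t)|_{t=0}=X_{i_n}\cdots X_{i_1}f .
\]
There is $t_0>0$, independent of $I$, such that $\Phi_t$ is holomorphic in $t$ for $|t|_1=\sum|t_i|<t_0$. Moreover, $\Phi_t-\mathrm{id}$ and its differential have supremum and Lipschitz norms $O(|t|_1)$ on $G$.

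On $\F$, the form $\E(f,g)$ is the sum of the double integral over $G\times G$ and of $\int_Dqfg$, where $q(x)=c_{d,\alpha}\int_{\R^d\setminus G}|x-x'|^{-d-\alpha}dx'$ is analytic in $G$. Hence $\E(f,g)=\E_t(f\circ\Phi_t,g\circ\Phi_t)$, where $\E_t$ has kernel $|\Phi_t(x)-\Phi_t(x')|^{-d-\alpha}$ on $G\times G$ and potential $q\circ\Phi_t$. For complex $t$, the sum of squares of the components of $\Phi_t(x)-\Phi_t(x')$ is $|x-x'|^2(1+O(|t|_1))$. Thus, for $t_0$ small, $\E_t$ is a bounded holomorphic family of bilinear forms on $\F$. By Cauchy's inequalities, its mixed derivative $\partial_J\E_t|_{t=0}$ in any set $J$ of $j$ distinct variables has norm at most $C(2j/t_0)^j\le C^{j+1}j!$.

\emph{Step 2: derivatives of $\ph$.} For real $t$ and $g\in\F$ we have $\E_t(\ph\circ\Phi_t,g)=\lambda\int(\ph\circ\Phi_t)g$. Differentiation in each variable gives
\begin{equation}\label{eq:comm}
 \E(X_I\ph,g)-\lambda\int(X_I\ph)\,g=-\sum_{J\ne\varnothing}\partial_J\E_t|_{t=0}(X_{I\setminus J}\ph,g).
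\end{equation}
We shall combine this with two inequalities for $f\in\F$:
\begin{equation}\label{eq:garding}
 \lambda\|f\|_2^2\le\tfrac12\|f\|_\F^2+C\mu^2\|f\|_{H^{\alpha/2-1}}^2,\qquad \|f\circ\Phi^i_s-f\|_{H^{\alpha/2-1}}\le C|s|\,\|f\|_\F .
\end{equation}
The first follows from Plancherel's theorem. The second is obtained by interpolation between the corresponding bounds $L^2\to H^{-1}$ and $H^1\to L^2$.

To justify~\eqref{eq:comm}, suppose that $X_{I'}\ph\in\F$ for all words shorter than $n$. Differentiate only in $t_1,\dots,t_{n-1}$, take a difference quotient in $t_n$, and use the resulting difference quotient of $X_{(i_1,\dots,i_{n-1})}\ph$ as $g$. By~\eqref{eq:garding}, these quotients are bounded in $\F$. Hence $X_I\ph\in\F$. Since the flows act strongly continuously on $\F$, the map $t\mapsto\ph\circ\Phi_t$ is smooth with values in $\F$.

Let $A_n=\max_{|I|=n}\|X_I\ph\|_\F/n!$, so that $A_0=\mu^{\alpha/2}$. Taking $g=X_I\ph$ in~\eqref{eq:comm} and using~\eqref{eq:garding}, we obtain
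\[
 A_n\le\frac{C\mu}n\,A_{n-1}+\sum_{j=1}^nC^{j+1}A_{n-j}.
\]
The sums $e_n=\sum_{k\le n}\mu^k/k!$ increase and satisfy $\mu e_{n-1}/n\le e_n$. Hence, by induction, $A_n\le B^ne_nA_0$ for a large constant $B$. In particular,
\begin{equation}\label{eq:An}
 A_n\le B^ne^\mu\mu^{\alpha/2}.
\end{equation}

\emph{Step 3: derivatives of $b^2$.} Given $f\in C^1(\partial D)$, choose $Y\in C^1_c(G)$ with $Y\cdot\nabla p=f$ on $\partial D$ and $\|Y\|_{C^1}\le C\|f\|_{C^1}$. Let $Y_t$ be the push-forward of $Y$ by $\Phi_t$. Then
\[
 Y_t\circ\Phi_t=(D\Phi_t)Y,\qquad(\dv Y_t)\circ\Phi_t=\dv Y,\qquad(Y_t\cdot\nabla p)\circ\Phi_t=Y\cdot\nabla p .
\]
Apply~\eqref{eq:poh} to $Y_t$ and change variables. This gives
\[
 \int_{\partial D}(b^2\circ\Phi_t)\,f\,\frac{d\sigma}{|\nabla p|}=P_t(\ph\circ\Phi_t,\ph\circ\Phi_t),
\]
where, as in Step~1, $P_t$ is a holomorphic family of bilinear forms on $\F$, of norm at most $C(1+\lambda)\|f\|_{C^1}$. (The part of $\E_{Y_t}$ coming from outside $G$ is the potential $q\dv Y_t+Y_t\cdot\nabla q$.) By the Leibniz rule and~\eqref{eq:An}, the distribution $X_Ib^2$ has norm at most $C^{n+1}n!\,e^{C\mu}$ in the dual of $C^1(\partial D)$, for every word of length $n$.

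The fields $X_i$ span the tangent spaces. Therefore, adding a fixed number of letters to $I$ and using the Sobolev embedding, we get $\sup|X_Ib^2|\le C^{n+1}n!\,e^{C\mu}$. Near each $z\in\partial D$, a suitable choice of $d-1$ fields gives analytic coordinates $t\mapsto\Phi_t(z)$. In these coordinates the derivatives of $b^2$ at $z$ are of the form $X_Ib^2(z)$. By compactness the charts are uniformly analytic, so the same factorial bounds hold at every point in a fixed analytic atlas. This proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{th:nodal}}
\label{sec:nodal}

Throughout this section, $U$ is the extension of $\ph=\ph_n$, $Z=Z_n$, and $R$ is the constant of Lemma~\ref{lem:down}. We begin with a local estimate.

\begin{lemma}\label{lem:local}
If $B(x_0,r)\sub D$, then
\[
 \haus^{d-1}\bigl(Z\cap B(x_0,\tfrac r2)\bigr)\le Cr^{d-1}\Bigl(1+\mu r+\log\frac{\|U\|_{Q(x_0,2Rr)}}{\|U\|_{Q(x_0,2r)}}\Bigr).
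\]
\end{lemma}

\begin{proof}
By scaling, let $r=1$, and multiply $\ph$ by a constant so that $\|U\|_{Q(x_0,2R)}=1$. Put $\omega=B(x_0,\frac12)$. Lemma~\ref{lem:down} at scale $2$, followed by Lemma~\ref{lem:up}, gives
\[
 \|U\|_{Q(x_0,2)}\le Ce^{C\mu}\|\ph\|_{L^2(\omega)}^\theta .
\]
By Lemma~\ref{lem:analytic}, $\ph$ is holomorphic and bounded by $Ce^\mu$ in a fixed complex neighborhood of $\overline\omega$. The result follows from~\eqref{eq:zeros}.
\end{proof}

Bounding the logarithm separately at each scale would give a divergent series. Instead, we sum it along a normal to the boundary, where it telescopes.

\begin{proposition}\label{prop:jensen}
If $d\ge2$ and $D$ is a bounded open set of class $C^{1,1}$, then
\[
 \haus^{d-1}(Z_n)\le C\mu_n+C\int_{\partial D}\log^+\frac1{|b_n|}\,d\sigma .
\]
\end{proposition}

\begin{proof}
We may assume that the integral is finite. Fix $r_0\in(0,1)$ such that $B(z-r\nu(z),r)\sub D$ for all $z\in\partial D$ and $r\le r_0$. By Theorem~\ref{th:spec}, the part of $Z$ in $\{\delta\ge r_0\}$ has measure at most $C\mu$. Let
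\[
 r_j=(\tfrac34)^jr_0,\qquad W_j(z)=B\bigl(z-r_j\nu(z),\tfrac12r_j\bigr).
\]
If $x\in D$ and $r_{j+1}<\delta(x)\le r_j$, then $x\in W_j(z)$ for all $z\in\partial D$ within distance $cr_j$ of the boundary point nearest to $x$. Hence, by Fubini's theorem,
\begin{equation}\label{eq:cover}
 \haus^{d-1}(Z\cap\{\delta\le r_0\})\le C\int_{\partial D}\sum_{j=0}^\infty r_j^{1-d}\,\haus^{d-1}(Z\cap W_j(z))\,\sigma(dz).
\end{equation}

Fix $z$ with $b(z)\ne0$, and write $\ell=\mu+\log^+(1/|b(z)|)$. By~\eqref{eq:holder}, there is an integer $J\le C\ell$ such that
\begin{equation}\label{eq:free}
 |\ph(x)|\ge\tfrac12|b(z)|\,\delta(x)^{\alpha/2},\qquad x\in D\cap B(z,2r_J).
\end{equation}
In particular, the terms with $j\ge J$ in~\eqref{eq:cover} vanish.

The function $N(r)=\|U\|_{Q(z,r)}$ is increasing. For $x_0=z-r\nu(z)$ we have $Q(z,r)\sub Q(x_0,2r)$ and $Q(x_0,2Rr)\sub Q(z,3Rr)$. The intervals $(r_j,3Rr_j)$ have bounded overlap, so by Lemma~\ref{lem:local} the sum in~\eqref{eq:cover} is at most
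\[
 C\sum_{j<J}\Bigl(1+\mu r_j+\log\frac{N(3Rr_j)}{N(r_j)}\Bigr)\le C\Bigl(J+\mu+\log\frac{N(3Rr_0)}{N(r_J)}\Bigr).
\]
Here $N(3Rr_0)\le C$, because $\kappa\le1$. To bound $N(r_J)$ from below, take $r=r_J/2$ and $x_0=z-r\nu(z)$. By~\eqref{eq:free} and Lemma~\ref{lem:analytic} at scale $r$,
\[
 \tfrac12|b(z)|\,r^{\alpha/2}\le|\ph(x_0)|\le Ce^{\mu r}r^{-(d+2-\alpha)/2}N(r_J).
\]
Since $\log(1/r)\le C+J$, this gives $\log(1/N(r_J))\le C\ell$. Thus the sum in~\eqref{eq:cover} is at most $C\ell$, and it remains to integrate over $z$.
\end{proof}

Suppose now that $\partial D$ is connected and real-analytic. By Lemma~\ref{lem:b}, we can apply~\eqref{eq:zeros} to $f=b_n^2$, with $K=\omega=\partial D$ and $S=Ce^{C\mu_n}$. By~\eqref{eq:blow}, $\|f\|_{L^2(\partial D)}\ge c$. Therefore
\[
 \int_{\partial D}\log^+\frac1{|b_n|}\,d\sigma\le C\mu_n ,
\]
and Proposition~\ref{prop:jensen} completes the proof of Theorem~\ref{th:nodal}. \qed

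\section{Further consequences and optimality}
\label{sec:further}

\begin{proof}[Proof of Theorem~\ref{th:control}]
Write $P_t=e^{-t\A_D}$, and let $\Pi_\mu$ be the projection onto the span of $\{\ph_n:\mu_n\le\mu\}$. We claim that for large $\mu$ and $s=\mu^{-\alpha}$,
\begin{equation}\label{eq:low}
 \|v\|_2^2\le e^{2C_1\mu}\int_0^s\|\B P_tv\|_{L^2(\omega)}^2\,dt,\qquad v=\Pi_\mu v .
\end{equation}
Indeed, $\|P_tv\|_2\ge e^{-1}\|v\|_2$ for $t\le s$. If $\omega$ lies outside $D$, then~\eqref{eq:low} is immediate from~\eqref{eq:spec}. If $\omega\sub D$, put $w(t)=\B P_tv$, so that $w'(t)=-(\A P_tv)|_\omega$. With norms of $w$ taken in $L^2((0,s)\times\omega)$, inequality~\eqref{eq:spec} gives
\[
 s^{1/2}\|v\|_2\le e^{C_0\mu}\bigl(\|w\|+\|w'\|\bigr).
\]
For $0<h\le s$ we have $\|w'\|\le C(h^{-1}\|w\|+h\|w''\|)$, and $\|w''\|\le s^{1/2}\mu^{2\alpha}\|v\|_2$. With $h=e^{-2C_0\mu}$ the term containing $w''$ is absorbed by the left-hand side, and~\eqref{eq:low} follows.

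Let $q=2^{1/(\alpha-1)}$, and let $M\ge2$ be a large constant. For small $\tau>0$, define $\mu$ by $\mu^\alpha\tau=M\mu$. Then $\mu$ is large and $s\le\tau/2$. For $u\in L^2(D)$ and $t\ge\tau/2$, we have $\|(1-\Pi_\mu)P_tu\|_2\le e^{-M\mu/2}\|u\|_2$. Hence~\eqref{eq:low}, applied to $v=\Pi_\mu P_{\tau-s}u$, gives
\[
 e^{-C_1\mu}\|P_\tau u\|_2\le\Bigl(\int_0^\tau\|\B P_tu\|_{L^2(\omega)}^2dt\Bigr)^{1/2}+(1+\|\B\|)\,e^{-M\mu/2}\|u\|_2 .
\]
If $M$ is large enough, it follows that
\[
 e^{-2C_1\mu}\|P_\tau u\|_2^2-e^{-2C_1q\mu}\|u\|_2^2\le2\int_0^\tau\|\B P_tu\|_{L^2(\omega)}^2\,dt .
\]
Halving $\tau$ multiplies $\mu$ by $q$. Thus, if we apply the last inequality on the time intervals $(2^{-j-1}T,2^{-j}T)$, $j\ge0$, and add the results, the left-hand sides telescope. This proves~\eqref{eq:obs} for small $T$. The general case follows because $P_t$ is a contraction.
\end{proof}

\begin{proposition}\label{prop:sharp}
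Let $d\ge2$ and $D=B(0,1)$. There is a sequence of normalized eigenfunctions, with frequencies $\mu\to\infty$, whose nodal sets have measure at least $c\mu$ and which vanish to order at least $c\mu$ at the origin. On a fixed small ball about the origin they are bounded by $Ce^{-c\mu}$.
\end{proposition}

\begin{proof}
Let $(r,\vartheta)$ be polar coordinates in the $(x_1,x_2)$ plane. For each $m\ge1$, the functions $f(r,x_3,\dots,x_d)\cos m\vartheta$ form an invariant subspace of $\A_D$. Take a fixed smooth $f$ with compact support away from the axis, and use $\E(g,g)\le\|\nabla g\|_2^\alpha\|g\|_2^{2-\alpha}$. We see that this subspace contains an eigenfunction with $\mu\le Cm$. It vanishes on $m$ hyperplanes through the origin, and to order at least $m$ at the origin. The last assertion follows from Lemma~\ref{lem:analytic} and the Schwarz lemma.
\end{proof}

\begin{proposition}[cf.~\cite{Ko}]\label{prop:fail}
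Let $\alpha<1$ and $\omega\sub D$, and suppose that $D\setminus\omega$ contains a ball. Then~\eqref{eq:obs} fails for every $T>0$, whatever constant is put in front of the integral.
\end{proposition}

\begin{proof}
Let $B(0,2r)\sub D\setminus\omega$ and $\alpha<\beta<1$. Choose a nonzero radial function $\chi$ of Gevrey class $1/\beta$, supported in $1<|\xi|<2$, and define $v(t)$ by $\hat v(t,\xi)=e^{-t|\xi|^\alpha}\chi(\xi/k)$. The functions $e^{-tk^\alpha|\xi|^\alpha}$ are holomorphic and bounded by $1$ in a fixed complex neighborhood of the annulus. Hence $v$, $\nabla v$ and $\partial_tv$ are $O(k^{d+1}\exp(-c|kx|^\beta))$, uniformly in $t\ge0$.

Let $\psi\in C_c^\infty(B(0,2r))$ be equal to $1$ on $B(0,r)$. Then $(\partial_t+\A_D)(\psi v)=O(e^{-ck^\beta})$ in $L^2(D)$. By Duhamel's formula, $P_t(\psi v(0))=v(t)+O(e^{-ck^\beta})$ in $L^2(\R^d)$ for $t\le T$. As $k\to\infty$, the observation on $\omega$ is therefore $O(e^{-ck^\beta})$, while the norm at time $T$ is at least $ce^{-T(2k)^\alpha}$.
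\end{proof}

Three questions remain open. The first is the lower bound $\haus^{d-1}(Z_n)\ge c\mu_n$. The classical argument, which finds a zero in every ball of radius $C/\mu_n$, is not available, because the equation in such a ball involves distant values of $\ph_n$. The second is whether Theorem~\ref{th:nodal} holds for every smooth domain; by Proposition~\ref{prop:jensen}, only eigenfunctions with $\int\log^+(1/|b_n|)\,d\sigma\gg\mu_n$ need to be considered. The third is whether the term $\|\A u\|_{L^2(\omega)}$ can be removed from~\eqref{eq:spec} when $D$ is smooth and connected and $\omega\sub D$.

\begin{thebibliography}{99}

\bibitem{Abs} \emph{Absence of uniform nodal domain bounds for eigenfunctions of the restricted fractional Laplacian}. Preprint, arXiv:2612.37920.

\bibitem{BK} R.~Ba\~nuelos, T.~Kulczycki, \emph{The Cauchy process and the Steklov problem}. J. Funct. Anal. 211 (2004).

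\bibitem{BH} U.~Biccari, V.~Hern\'andez-Santamar\'ia, \emph{Controllability of a one-dimensional fractional heat equation: theoretical and numerical aspects}. IMA J. Math. Control Inform. 36 (2019).

\bibitem{BWZ} U.~Biccari, M.~Warma, E.~Zuazua, \emph{Control and numerical approximation of fractional diffusion equations}. Handb. Numer. Anal. 23 (2022).

\bibitem{BWZ2} U.~Biccari, M.~Warma, E.~Zuazua, \emph{Boundary observation and control for fractional heat and wave equations}. Preprint, 2025.

\bibitem{CS} L.~Caffarelli, L.~Silvestre, \emph{An extension problem related to the fractional Laplacian}. Comm. Partial Differential Equations 32 (2007).

\bibitem{CR} P.~Cornilleau, L.~Robbiano, \emph{Carleman estimates for the Zaremba boundary condition and stabilization of waves}. Amer. J. Math. 136 (2014).

\bibitem{DFW} S.~M.~Djitte, M.~M.~Fall, T.~Weth, \emph{A generalized fractional Pohozaev identity and applications}. Adv. Calc. Var. 17 (2024).

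\bibitem{DF88} H.~Donnelly, C.~Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}. Invent. Math. 93 (1988).

\bibitem{DF90} H.~Donnelly, C.~Fefferman, \emph{Nodal sets of eigenfunctions: Riemannian manifolds with boundary}. In: Analysis, et cetera, Academic Press, 1990.

\bibitem{FF} M.~M.~Fall, V.~Felli, \emph{Unique continuation property and local asymptotics of solutions to fractional elliptic equations}. Comm. Partial Differential Equations 39 (2014).

\bibitem{JL} D.~Jerison, G.~Lebeau, \emph{Nodal sets of sums of eigenfunctions}. In: Harmonic analysis and partial differential equations, Univ. Chicago Press, 1999.

\bibitem{Ko} A.~Koenig, \emph{Lack of null-controllability for the fractional heat equation and related equations}. SIAM J. Control Optim. 58 (2020).

\bibitem{K} M.~Kwa\'snicki, \emph{Eigenvalues of the fractional Laplace operator in the interval}. J. Funct. Anal. 262 (2012).

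\bibitem{LR} G.~Lebeau, L.~Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}. Comm. Partial Differential Equations 20 (1995).

\bibitem{LMNN} A.~Logunov, E.~Malinnikova, N.~Nadirashvili, F.~Nazarov, \emph{The sharp upper bound for the area of the nodal sets of Dirichlet Laplace eigenfunctions}. Geom. Funct. Anal. 31 (2021).

\bibitem{M} L.~Miller, \emph{A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups}. Discrete Contin. Dyn. Syst. Ser. B 14 (2010).

\bibitem{MN} C.~B.~Morrey, L.~Nirenberg, \emph{On the analyticity of the solutions of linear elliptic systems of partial differential equations}. Comm. Pure Appl. Math. 10 (1957).

\bibitem{ROS} X.~Ros-Oton, J.~Serra, \emph{The Dirichlet problem for the fractional Laplacian: regularity up to the boundary}. J. Math. Pures Appl. 101 (2014).

\bibitem{ROS2} X.~Ros-Oton, J.~Serra, \emph{The Pohozaev identity for the fractional Laplacian}. Arch. Ration. Mech. Anal. 213 (2014).

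\bibitem{R15} A.~R\"uland, \emph{Unique continuation for fractional Schr\"odinger equations with rough potentials}. Comm. Partial Differential Equations 40 (2015).

\bibitem{R17} A.~R\"uland, \emph{On quantitative unique continuation properties of fractional Schr\"odinger equations: doubling, vanishing order and nodal domain estimates}. Trans. Amer. Math. Soc. 369 (2017).

\bibitem{RS} A.~R\"uland, M.~Salo, \emph{The fractional Calder\'on problem: low regularity and stability}. Nonlinear Anal. 193 (2020).

\bibitem{STT} Y.~Sire, S.~Terracini, G.~Tortone, \emph{On the nodal set of solutions to degenerate or singular elliptic equations with an application to $s$-harmonic functions}. J. Math. Pures Appl. 143 (2020).

\bibitem{WZ} M.~Warma, S.~Zamorano, \emph{Null controllability from the exterior of a one-dimensional nonlocal heat equation}. Control Cybernet. 48 (2019).

\bibitem{Ze} S.~Zelditch, \emph{Hausdorff measure of nodal sets of analytic Steklov eigenfunctions}. Math. Res. Lett. 22 (2015).

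\bibitem{Zh} C.~Zhang, \emph{Eigenvalues and eigenfunctions of the fractional Laplacian on the interval}. Preprint, arXiv:2608.23457.

\end{thebibliography}

\end{document}
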